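\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cX}{\mathcal X}\newcommand{\cT}{\mathcal T}\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}\newcommand{\cI}{\mathcal I}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\bb}{\mathbf b}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fp}{\mathfrak p}
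\newcommand{\pts}[1]{\langle #1\rangle}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\av}{av}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\age}{age}\DeclareMathOperator{\Bx}{Box}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\pr}{pr}

\title{Harmonic Analysis and the Batyrev--Manin Conjecture for Toric Stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the asymptotic formula predicted by the stacky Batyrev--Manin conjecture of Darda and Yasuda for every toric stack over a number field, split or not, and every big raised line bundle. The proof transfers the count to the idele class group of an \'etale algebra, where Fourier analysis shows that ideals equidistribute. It allows local conditions at all places, and so also counts Campana, Darmon and weak Campana points on non-split toric varieties. For rigid heights the leading constant is a finite sum of Euler products.
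\end{abstract}

\section{Introduction}
Let $K$ be a number field and $\cX$ a smooth proper Deligne--Mumford stack over $K$ with projective coarse space. Write $\cX\pts K$ for the set of isomorphism classes of its $K$-points. Counting these by height includes both Manin's problem, when $\cX$ is a variety, and Malle's problem, when $\cX=BG$; see \cite{ESZB}.

Darda and Yasuda \cite{DYconj} attach a height $H$ to each \textbf{raised line bundle} $(\cL,c)$, which is a line bundle together with a real function $c$ on the twisted sectors of $\cX$. Such pairs have classes in an orbifold N\'eron--Severi space. This space contains a canonical class $K_{\rm orb}$ and a pseudo-effective cone, and $(\cL,c)$ is \textbf{big} if it lies in the interior of the cone. Let $a(\cL,c)$ be the least $t$ for which $t[\cL,c]+K_{\rm orb}$ is pseudo-effective. Let $b(\cL,c)$ be the codimension of the smallest face containing that class. The \textbf{stacky Batyrev--Manin conjecture} \cite[Section 9]{DYconj} predicts, under suitable hypotheses, that outside a thin set the number of points of height at most $B$ is asymptotic to
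\[
C\,B^{a(\cL,c)}(\log B)^{b(\cL,c)-1},\qquad C>0.
\]

Toric stacks are the basic test case. Toric varieties were treated by Batyrev and Tschinkel \cite{BT96,BT98}, and weighted projective stacks with quasi-toric heights by Darda \cite{Darda}. Toric stacks of dimension zero are the stacks $B\Delta$ with $\Delta$ finite and commutative, and these are handled in \cite{Wright,AO,DYtors}. For general toric stacks the following is known. Here $\cT\subseteq\cX$ is the open stacky torus.

\begin{theorem*}[Darda--Yasuda; Theorem 1.3.1 of \cite{DYtoric}]
Suppose that $\cX$ is a split toric stack and that $H$ is a specific height attached to $-K_{\rm orb}$. Then
\[
\#\{x\in\cT\pts K: H(x)\le B\}\sim CB(\log B)^{\rho(\cX)+j-1},
\]
where $C>0$, $\rho(\cX)$ is the Picard number, and $j$ is the number of twisted sectors.
\end{theorem*}

For split stacks over $\Q$, Bongiorno \cite{Bon1,Bon2} has since obtained a multi-height version and a Tamagawa interpretation of the constant. The introduction of \cite{DYtoric} leaves open both the non-split case and the case of general raised line bundles. We settle the two together.

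\begin{theorem}\label{thm:main}
Suppose that
\begin{enumerate}[(a)]
\item $\cX$ is a toric stack over $K$ (Definition \ref{def:stack}), possibly non-split and possibly with nontrivial generic stabilizer;
\item $(\cL,c)$ is a big raised line bundle on $\cX$;
\item $H$ is the height defined by any adelic metric on $\cL$ and any raising datum for $c$.
\end{enumerate}
Then there is a constant $C>0$ such that
\[
\#\{x\in\cT\pts K:H(x)\le B\}\sim C\,B^{a(\cL,c)}(\log B)^{b(\cL,c)-1}.
\]
\end{theorem}

Only the toric boundary is removed, and no nefness, adequacy or rigidity is assumed. In particular, the conjecture for Fano stacks \cite[Conjecture 5.6]{DYconj} holds for all toric Fano stacks.

We can also impose local conditions everywhere. A toric stack comes with a finitely generated Galois module $N$ and ray generators $\bb_\rho\in N$. Outside a finite set $S$ of places, each $x\in\cT\pts K$ has a valuation $n_v(x)\in N$. Write $x_S$ for the image of $x$ in $\cT_S=\prod_{v\in S}\cT\pts{K_v}$.

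\begin{theorem}\label{thm:general}
Let $\cX$ and $H$ be as in Theorem \ref{thm:main}, and let $S$ be sufficiently large. Suppose that
\begin{enumerate}[(a)]
\item $\cM\subseteq N$ is Galois-stable, contains $0$ and a positive multiple of each $\bb_\rho$, and is not $\{0\}$;
\item $\omega:\cT_S\to\R_{\ge0}$ is bounded and continuous.
\end{enumerate}
Let $Z(B)$ be the sum of $\omega(x_S)$ over all $x\in\cT\pts K$ with $H(x)\le B$ and $n_v(x)\in\cM$ for every $v\notin S$. Then
\[
Z(B)=(C+o(1))\,B^a(\log B)^{b-1},
\]
with $a>0$ and $b\ge1$ as in Definition \ref{def:ab} and $C$ as in \eqref{eq:C}. The constant $C$ is positive if and only if the conditions are \textbf{viable}, meaning that $Z(B)$ is not identically zero.
\end{theorem}

Viability is known to be the criterion for positivity in dimension zero, by work of Wood \cite{Wood} and of Alberts and O'Dorney \cite{AO}, whose term we use. When $\cX$ is a variety, Theorem \ref{thm:general} counts $\cM$-points in the sense of Moerman \cite{Moerman}, who treated split toric varieties with big and nef heights. Two special cases follow. In both, the conditions are imposed outside $S$.

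\begin{corollary}\label{cor:campana}
\begin{enumerate}[(i)]
\item Let $X$ be a smooth projective toric variety over $K$, split or not. Give its geometric boundary components $D_\rho$ Galois-invariant integer multiplicities $e_\rho\ge1$, and let $\cL$ be big. The Campana points of the torus, and likewise the Darmon points, have counting function asymptotic to $CB^a(\log B)^{b-1}$ with $C>0$. Here $a$ is the least $t$ for which
\[
t\cL+K_X+\sum_\rho(1-1/e_\rho)D_\rho
\]
is pseudo-effective, and $b$ is the codimension of the smallest face containing this class.
\item Let $L/K$ be any extension of degree at least $2$, and let $e\ge1$. Consider the points of $\mathbb P(L)$ whose primitive local representatives have norm of valuation $0$ or at least $e$. Their number with anticanonical height at most $B$ is asymptotic to $CB^{1/e}(\log B)^{b-1}$ with $C>0$. Here $b$ is the number of Galois orbits of $e$-element multisets of $K$-embeddings $L\to\bar K$ that omit at least one embedding.
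\end{enumerate}
\end{corollary}

The exponents in (i) are those predicted in \cite{PSTVA}. They were known in the split case \cite{PS,Moerman} and for the log-anticanonical height \cite{SS}. Part (ii) extends a theorem of Streeter \cite{Streeter} for Galois extensions.

The proof needs no meromorphic continuation of a height zeta function. The valuations that cost the least height form a finite Galois set, and hence define an \'etale $K$-algebra. Up to an absolutely convergent correction, points are indexed by ideals of this algebra, and these equidistribute by Hecke's theorem. The comparison with Hecke characters of such an algebra goes back to Draxl \cite{Draxl} and is central to \cite{BT98}. Carrying it out on measures gives positivity of $C$ directly. The cost is that we obtain no error term, whereas \cite{DYtoric} has a power saving for its height.

\section{Adelic points of a stacky torus}

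Put $\Gamma=\Gal(\bar K/K)$. For an element $n$ of an abelian group $N$, we write $\bar n$ for its image in $N_\R=N\otimes\R$.

\subsection{Stacky fans with Galois action}

A \textbf{stacky fan over $K$} consists of
\begin{itemize}
\item a nonzero finitely generated abelian group $N$ with a continuous $\Gamma$-action;
\item a $\Gamma$-stable complete projective simplicial fan $\Sigma$ in $N_\R$;
\item a $\Gamma$-equivariant choice, for each ray $\rho$, of $\bb_\rho\in N$ with $\bar\bb_\rho$ spanning $\rho$.
\end{itemize}

\begin{definition}\label{def:stack}
Choose a finite $\Gamma$-stable generating set $\cA\subseteq N$ containing every $\bb_\rho$. Let $\beta:\Z^\cA\to N$ be the tautological map and $N_1$ its kernel. Let $T_0$ and $T_1$ be the $K$-tori with cocharacter lattices $\Z^\cA$ and $N_1$. In the form of affine space whose coordinates are indexed by $\cA$, let $Y$ be the open set on which the vanishing coordinates are the $\bb_\rho$ of a single cone. The \textbf{toric stack} and its \textbf{stacky torus} are
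\[
\cX=[Y/T_1]\supseteq\cT=[T_0/T_1].
\]
\end{definition}

Enlarging $\cA$ replaces $Y$ by $Y\times T'$ for a torus $T'$, and $T_1$ by an extension of $T'$ by $T_1$. So $\cX$ does not depend on $\cA$. Over $\bar K$ it is the stack of \cite{BCS}, in the extended presentation of \cite{Jiang}; this presentation is also used for counting in \cite{Bon1}. The stack is \textbf{split} if $\Gamma$ acts trivially on $N$. Its generic stabilizer is the finite group scheme $\Delta=\ker(T_1\to T_0)$.

For a field $L\supseteq K$, the set $\cT\pts L$ is the hypercohomology group $\mathbb H^1(L,T_1\to T_0)$. We write it additively. There is an exact sequence
\[
T_1(L)\to T_0(L)\xrightarrow{\ \beta\ }\cT\pts L\to H^1(L,T_1).
\]
Let $E/K$ be the finite Galois extension cut out by $N$. If $L\supseteq E$, then Hilbert's Theorem 90 gives $\cT\pts L=N\otimes L^\times$.

\begin{example}\label{ex:gerbe}
A split stacky torus is a product of a torus and $B\Delta$, but this fails in general. Let $E/K$ be quadratic and let $N=\Z^2/\Z(2,-2)$, with $\Gamma$ exchanging the coordinates through $\Gal(E/K)$. Take $\bb_\pm=\pm(1,1)$. Then $\cT$ is a $\mu_2$-gerbe over $\Gm$, and a point of $K^\times$ lifts to $\cT\pts K$ exactly when it is a norm from $E$.
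\end{example}

\subsection{Valuations}

Let $S$ be a finite set of places containing the infinite places and those ramified in $E$. For each place $v$ fix a place $\tilde v$ of $E$ above it, with decomposition group $\Gamma_v$. Extend the normalized absolute value $|\cdot|_v$ to $E_{\tilde v}$. Composing $\cT\pts{K_v}\to N\otimes E_{\tilde v}^\times$ with $-\log|\cdot|_v$ and with $\ord_{\tilde v}$ gives homomorphisms
\[
\ell_v:\cT\pts{K_v}\to N_\R,\qquad n_v:\cT\pts{K_v}\to N^{\Gamma_v}\quad(v\notin S).
\]
For $v\notin S$ we have $\ell_v=(\log q_v)\bar n_v$, where $q_v$ is the size of the residue field. The group $\cT\pts{K_v}$ is locally compact, with $T_0(K_v)/\mathrm{im}\,T_1(K_v)$ as an open subgroup of finite index.

Put $D=\bigoplus_{v\notin S}N^{\Gamma_v}$ and $\ell_S=(\ell_v)_{v\in S}$. A global point $x$ has valuation vector $n(x)=(n_v(x))_v\in D$.

Let $V=N_\R^\Gamma$, and let $\av:N_\R\to V$ be the averaging projection. We identify $V^*$ with $\Hom_\Gamma(N,\R)$. Define $\deg:\cT_S\times D\to V$ by
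\[
\deg(y,d)=\av\Big(\sum_{v\in S}\ell_v(y_v)+\sum_{v\notin S}\bar d_v\log q_v\Big).
\]
Each element of $\Hom_\Gamma(N,\Z)$ maps $\cT\pts K$ to $K^\times$. The product formula therefore gives
\begin{equation}\label{eq:product}
\deg(x_S,n(x))=0\qquad(x\in\cT\pts K).
\end{equation}

\begin{lemma}\label{lem:finite}
\begin{enumerate}[(a)]
\item Each $\ell_v$ is continuous and proper.
\item For every $d\in D$ and every unit cube $Q\subseteq N_\R^S$, there are $O(1)$ points $x\in\cT\pts K$ with $n(x)=d$ and $\ell_S(x)\in Q$. The bound is independent of $d$ and $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T=T_0/\mathrm{im}\,T_1$. Since $T_0\to T$ is smooth and $H^1(K_v,\Delta)$ is finite, the homomorphism $\cT\pts{K_v}\to T(K_v)$ is open with finite kernel. It is therefore proper. The logarithm map $T(K_v)\to N_\R$ is also proper, and (a) follows.

For (b), take differences. It suffices to show that only finitely many $x$ have $n(x)=0$ and $\ell_S(x)$ in a given bounded set. The kernel of $\cT\pts K\to\cT\pts E$ is the finite group $H^1(\Gal(E/K),\Delta(E))$. Moreover
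\[
\cT\pts E=N\otimes E^\times\cong(E^\times)^r\times\prod_iE^\times/E^{\times k_i}.
\]
The image of $x$ is Galois-invariant. So it has valuation zero at every place of $E$ not above $S$, and bounded logarithm at every place above $S$. Its coordinates in $E^\times$ are thus $S$-units of bounded height. Its other coordinates lie in the subgroups of $E^\times/E^{\times k_i}$ with trivial valuations outside $S$, which are finite.
\end{proof}

\section{Multiplicative heights}

Every $y\in N_\R$ is uniquely a sum $\sum_\rho r_\rho(y)\bar\bb_\rho$ with coefficients $r_\rho(y)\ge0$ supported on the rays of one cone. For $n\in N$ put $r_\rho(n)=r_\rho(\bar n)$, and set
\[
\{n\}=n-\sum_\rho\lfloor r_\rho(n)\rfloor\bb_\rho,\qquad
\Bx=\{n: r_\rho(n)<1\text{ for all }\rho\},\qquad
\cG_0=\{\bb_\rho\}_\rho\cup(\Bx\setminus\{0\}).
\]

\begin{definition}
A \textbf{weight} is a $\Gamma$-invariant function $\varphi:N\to\R$ with $\varphi(0)=0$ and
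\[
\varphi(n)=\varphi(\{n\})+\sum_\rho\lfloor r_\rho(n)\rfloor\varphi(\bb_\rho).
\]
Its \textbf{slope} is the function $\psi=\sum_\rho\varphi(\bb_\rho)r_\rho$ on $N_\R$. It is \textbf{big} if $\varphi+m>0$ on $\cG_0$ for some $m\in V^*$. A \textbf{height of weight $\varphi$} is a function
\[
H(x)=\exp\Big(h_S(x_S)+\sum_{v\notin S}\varphi(n_v(x))\log q_v\Big),
\]
where $h_S:\cT_S\to\R$ is continuous and $h_S-\sum_{v\in S}\psi\circ\ell_v$ is bounded.
\end{definition}

Weights correspond bijectively to $\Gamma$-invariant functions on the finite set $\cG_0$. Every $m\in V^*$ is a weight. By \eqref{eq:product}, a height of weight $\varphi$ is also a height of weight $\varphi+m$, after adding $\sum_{v\in S}m\circ\ell_v$ to $h_S$.

\subsection{Raised line bundles as weights}

For split stacks the following dictionary is in \cite{BCS,DYtoric,DYcone}. We check that it is compatible with the Galois action.

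\begin{proposition}\label{prop:dict}
\begin{enumerate}[(a)]
\item The sectors of $\cX$ correspond to the $\Gamma$-orbits in $\Bx$, and $\age(n)=\sum_\rho r_\rho(n)$. For almost all $v$, the residue of $x\in\cT\pts{K_v}$ is the sector of $\{n_v(x)\}$.
\item The orbifold N\'eron--Severi space is the space of weights modulo $V^*$. The class $-K_{\rm orb}$ is the weight equal to $1$ on $\cG_0$. The orbifold pseudo-effective cone is the image of the weights that are nonnegative on $\cG_0$.
\item If $\varphi$ represents $(\cL,c)$ and $S$ is large, then the height in Theorem \ref{thm:main} is a height of weight $\varphi$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The geometric sectors of $[Y/T_1]$ are the stacks $[Y^\gamma/T_1]$, where
\[
\gamma\in\Hom(\hat\Z(1),T_1)=N_1\otimes\Q/\Z
\]
has $Y^\gamma\ne\emptyset$. This condition says that the image of $\gamma$ in $(\Q/\Z)^\cA$ is supported on the rays of a cone.

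For $n\in N$, choose a lift $k\in\Z^\cA$ and regard $r(n)=(r_\rho(n))_\rho$ as an element of $\Q^\cA$. Then $r(n)-k\in N_1\otimes\Q$, and its class $\gamma(n)$ modulo $N_1$ depends only on $\{n\}$. The map $n\mapsto\gamma(n)$ is a $\Gamma$-equivariant bijection from $\Bx$ to the geometric sectors. Indeed, its inverse lifts $\gamma$ to $\tilde\gamma\in N_1\otimes\Q\subseteq\Q^\cA$ and returns $-\beta(\lfloor\tilde\gamma\rfloor)$. For $n\in\Bx$, the nonzero weights of $\gamma(n)$ on the tangent space are the nonzero $r_\rho(n)$. This gives the age.

Over the maximal unramified extension of $K_v$, represent $x$ by a point $z$ of $T_0$ with valuation $k\in\Z^\cA$, and put $n=\beta(k)=n_v(x)$. Let $l$ be the order of $\gamma(n)$, which is prime to $v$ for almost all $v$. Let $\varpi$ be a uniformizer. Multiply $z$ by the value at $\varpi^{1/l}$ of the cocharacter $l(r(n)-k)$ of $T_1$. The result has valuation $r(n)$, so it is an integral point of $Y$. It is equivariant for the embedding $\gamma(n):\mu_l\to T_1$. Hence it defines the representable extension of $x$ to the $l$-th root stack, and the residue of $x$ is $\gamma(n)$.

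(b) Real divisor classes on $\cX$ are the $\Gamma$-invariant combinations $\sum_\rho\psi_\rho\mathcal D_\rho$ of the boundary divisors, modulo $V^*$. To such a combination and a raising function $c$ we attach the weight
\[
\varphi(n)=\sum_\rho\psi_\rho r_\rho(n)+c(\{n\}).
\]
This is the required identification. The class $-K_{\rm orb}$ has $\psi_\rho=1$ and $c=1-\age$ on twisted sectors, so its weight is $1$ on $\cG_0$.

By \cite[Theorem 1.1]{DYcone}, the geometric cone is generated by the classes $u_n$ of the twisted sectors and the classes $[\mathcal D_\rho]-\sum_nr_\rho(n)u_n$. These are the indicator functions of the elements of $\cG_0$. A class over $K$ is pseudo-effective when it is so over $\bar K$, and a nonnegative representative can then be averaged over $\Gamma$.

(c) A power of $\cL$ is the pullback of a toric Cartier divisor on the coarse space. By the description of toric heights in \cite{BT98}, the logarithmic local height for $\cL$ is therefore $\psi\circ\ell_v$ at almost all places. At the remaining places it differs from this by a bounded continuous function. By (a), the raising datum contributes $c(\{n_v\})\log q_v$ at almost all places. It contributes a bounded continuous function at the others.
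\end{proof}

In particular, $(\cL,c)$ is big exactly when its weight is big.

\subsection{The exponents}

Fix a big weight $\varphi$ and a set $\cM$ as in Theorem \ref{thm:general}.

\begin{definition}\label{def:ab}
Let $a$ be the least $t\in\R$ for which some $m\in V^*$ satisfies
\begin{equation}\label{eq:LP}
t\varphi+m\ge1\quad\text{on }\cM\setminus\{0\}.
\end{equation}
Let $\cI$ be the set of $n\in\cM\setminus\{0\}$ at which equality holds for every solution $m$ with $t=a$. Let $I=\cI/\Gamma$, with orbit representatives $n_\alpha$. Define
\[
\Phi:\R^I\to V,\quad\Phi(\tau)=\sum_{\alpha\in I}\tau_\alpha\av(\bar n_\alpha),\qquad W=\ker\Phi,\qquad b=\dim W.
\]
\end{definition}

Write $n\preceq n'$ if $\{n\}=\{n'\}$ and $r_\rho(n)\le r_\rho(n')$ for all $\rho$. Let $\cG$ be the set of minimal elements of $\cM\setminus\{0\}$; it plays the role of the generators in \cite{Moerman}. It is $\Gamma$-stable, it is finite by Dickson's lemma, and it contains a positive multiple of each $\bb_\rho$. If $\cM=N$, then $\cG=\cG_0$.

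\begin{lemma}\label{lem:LP}
\begin{enumerate}[(a)]
\item The number $a$ exists and is positive, and $\cI$ is a nonempty $\Gamma$-stable subset of $\cG$.
\item There are $m\in V^*$ and $\eta\in(0,1]$ such that $\varphi'=a\varphi+m$ is positive on every $\bb_\rho$, equals $1$ on $\cI$, and is at least $1+\eta$ on $\cM\setminus(\cI\cup\{0\})$.
\item The space $W$ contains a vector $w$ with all coordinates positive.
\item Consider the $\Gamma$-invariant functions on $\cG$ modulo $V^*$, and the cone of classes of nonnegative functions. Then $a$ is the least $t$ for which $t\varphi-1$ lies in this cone, and the smallest face containing $a\varphi-1$ has codimension $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $n\preceq n'$, then any weight $\xi$ satisfies
\[
\xi(n')=\xi(n)+\sum_\rho(r_\rho(n')-r_\rho(n))\xi(\bb_\rho).
\]
A weight that is at least $1$ on $\cG$ is positive on each $\bb_\rho$. It therefore exceeds $1$ on the rest of $\cM\setminus\{0\}$. So \eqref{eq:LP} is a finite linear program, with constraints indexed by $\cG$. It is feasible because $\varphi$ is big.

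Since $\Sigma$ is complete, there is a nontrivial relation $\sum_{g\in\cG}k_g\bar g=0$ with $k_g\ge0$. Bigness gives $\sum k_g\varphi(g)>0$. Any feasible $t$ satisfies $t\sum k_g\varphi(g)\ge\sum k_g$, so the minimum is attained and is positive.

By convexity, some optimal $m$ gives equality only on $\cI$. If $\cI$ were empty, we could decrease $t$. The weight $\varphi'=a\varphi+m$ is positive on the $\bb_\rho$, so it has finite sublevel sets in $N$. This proves (a) and (b).

If (c) failed, Stiemke's theorem of the alternative would give $m'\in V^*$ that is nonnegative and not identically zero on $\cI$. Then $m+\varepsilon m'$ would be optimal for small $\varepsilon>0$, contrary to the definition of $\cI$.

The first claim of (d) restates the linear program. The functional $\xi\mapsto\sum w_\alpha\xi(n_\alpha)$ kills $V^*$ and is nonnegative on the cone. The face it cuts out is the image of the nonnegative functions vanishing on $\cI$. This face contains $\varphi'-1$ in its relative interior, and its codimension is $|I|-\operatorname{rank}\Phi=b$.
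\end{proof}

\section{Counting points}

We prove Theorem \ref{thm:general} for any height of big weight. Replace $H$ by $H^a$ and the weight by the $\varphi'$ of Lemma \ref{lem:LP}(b). From now on $\varphi$ and $h_S$ denote these normalized data, and $t=a\log B$. The slope is now positive away from the origin, so there are $c_1,c_2>0$ with
\begin{equation}\label{eq:coercive}
h_S\ge c_1\|\ell_S\|-c_2,\qquad\varphi(n)\ge c_1\|\bar n\|-c_2.
\end{equation}
Enlarge $\cA$ so that it contains $\cI$ and $\cG_0$. There are three steps.
\begin{enumerate}
\item We attach an idele class group to $\cI$ and record the equidistribution of ideals in it.
\item We count the points whose valuation vector differs from a given $d\in D$ by an ideal, with a bound uniform in $d$.
\item We sum over $d$ and show that the resulting constant is a sum of nonnegative terms.
\end{enumerate}

\subsection{Equidistribution of ideals}

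Let $K_\alpha$ be the field of definition of $n_\alpha$. The torus $R=\prod_{\alpha\in I}\Res_{K_\alpha/K}\Gm$ has cocharacter lattice $\Z^\cI$, so it is a factor of $T_0$. Put $R_S=\prod_{v\in S}R(K_v)$.

The group $D_R=\bigoplus_{v\notin S}(\Z^\cI)^{\Gamma_v}$ consists of the tuples $\fa=(\fa_\alpha)$ of fractional ideals of the $K_\alpha$ prime to $S$. We write $\fa\ge0$ if they are integral, and put $\cN\fa=\prod_\alpha\cN\fa_\alpha$. The primes $\fp$ above $v$ correspond to the $\Gamma_v$-orbits $o\subseteq\cI$, with $\cN\fp=q_v^{|o|}$. We have a continuous homomorphism
\[
\beta:R_S\times D_R\to\cT_S\times D.
\]
It is compatible with $\beta:R(K)\to\cT\pts K$, and it sends $\fp$ to $\sum_{n\in o}n$ in the component at $v$.

Let $J=(R_S\times D_R)/R(K)$, written additively. This is the product of the idele class groups of the $K_\alpha$, modulo the local units outside $S$. Define $\lambda:J\to\R^I$ by
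\[
\lambda_\alpha(u,\fa)=\log\cN\fa_\alpha-\sum_{v\in S}\log|N_{K_\alpha/K}u_{\alpha,v}|_v.
\]
Its kernel $J^1$ is compact. Let $s(\tau)\in R_S$ have component $\exp(-\tau_\alpha/[K_\alpha:\Q])$ at every infinite place of $K_\alpha$, and component $1$ elsewhere. Then $s$ is a section of $\lambda$, so $J=J^1\times s(\R^I)$. We claim that
\begin{equation}\label{eq:kill}
\deg\circ\beta=\Phi\circ\lambda,\qquad\beta(s(\tau))=0\quad(\tau\in W).
\end{equation}
The first identity follows from the definitions. For the second, at each infinite place $s(\tau)$ is the exponential of a $\Gamma$-invariant vector in $\R^\cI$. The image of this vector in $N_\R$ is $-\Phi(\tau)/[K:\Q]$. If $\tau\in W$, the vector lies in $(N_1\otimes\R)^\Gamma$, so its exponential comes from $T_1(K_v)$.

Let $\zeta^*$ be the product of the residues at $1$ of the Dedekind zeta functions of the $K_\alpha$, with the Euler factors above $S$ removed. Normalize Haar measure $dj$ on $J$ so that $J^1$ has mass $\zeta^*$ and $\R^I$ has Lebesgue measure. Define a second measure on $J$ by
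\[
\mu=\sum_{\fa\ge0}\frac{1}{\cN\fa}\,\delta_{(1,\fa)}.
\]

\begin{lemma}\label{lem:hecke}
The preimage under $\lambda$ of any unit cube has $\mu$-measure $O(1)$. For $F\in C_c(J)$,
\[
\int_JF(j-s(\tau))\,d\mu(j)\longrightarrow\int_JF\,dj\qquad\text{as }\min_\alpha\tau_\alpha\to\infty.
\]
\end{lemma}

\begin{proof}
The first claim holds because a number field has $O(X)$ ideals of norm at most $X$. By that claim and Fourier approximation on $J^1$, it suffices to treat
\[
F(j^1+s(\tau))=\chi(j^1)\prod_\alpha F_\alpha(\tau_\alpha),
\]
with $\chi$ a character of $J^1$ and $F_\alpha\in C^1_c(\R)$. The integral is then
\[
\prod_\alpha\ \sum_{\fa_\alpha}\frac{\chi_\alpha(\fa_\alpha)}{\cN\fa_\alpha}F_\alpha(\log\cN\fa_\alpha-\tau_\alpha).
\]
Here $\chi_\alpha$ is a unitary Hecke character of $K_\alpha$ that is trivial on the image of $s$. Unless it is trivial, it is not a power of the norm, so its $L$-function is entire. By Hecke's theorem \cite[Chapter XV]{Lang}, the sum of $\chi_\alpha$ over the ideals prime to $S$ of norm at most $X$ is then $o(X)$. For trivial $\chi_\alpha$ this sum is asymptotic to $X$ times the corresponding residue. Partial summation finishes the proof.
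\end{proof}

\subsection{Counting along ideals}

Write $\tr\tau=\sum_\alpha\tau_\alpha$, and scale the vector $w$ of Lemma \ref{lem:LP}(c) so that $\tr w=1$. Put
\[
W_0=W\cap\ker\tr,\qquad P=\{\tau\in W:\tau\ge0,\ \tr\tau=1\}.
\]
Both have dimension $b-1$. Fix a Lebesgue measure on $W_0$, which we take to be counting measure if $b=1$. It defines $\vol(P)>0$, a product measure on $W=W_0\oplus\R w$, and quotient measures on $J/s(W_0)$ and $J/s(W)$.

For $d\in D$ and a continuous function $f\ge0$ on $\cT_S$, set
\[
\Theta_{f,d}(u,\fb)=\sum_{\substack{x\in\cT\pts K\\ n(x)=d+\beta\fb}}f(x_S-\beta u),\qquad
\Omega_f(d)=\int_{J/s(W)}\Theta_{f,d}\,dj.
\]
The function $\Theta_{f,d}$ is invariant under $R(K)$, as one sees by translating $x$. It is invariant under $s(W)$ by \eqref{eq:kill}. Replacing $d$ by $d+\beta\fb$ translates it by $(1,\fb)$. Hence
\begin{equation}\label{eq:invariance}
\Omega_f(d)\text{ depends only on the class of $d$ in }\bar D=D/\beta(D_R).
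\end{equation}
Put $f_0=\omega e^{-h_S}$ and $\Omega=\Omega_{f_0}$.

\begin{proposition}\label{prop:model}
Let
\[
M(d,t)=\sum_{\fa\ge0}\ \sum_{\substack{x\in\cT\pts K,\ n(x)=d+\beta\fa\\ h_S(x_S)+\log\cN\fa\le t}}\omega(x_S).
\]
\begin{enumerate}[(a)]
\item We have $M(d,t)\ll e^t(1+\max(t,0))^{b-1}$, uniformly in $d\in D$ and $t\in\R$.
\item For fixed $d$, we have $e^{-t}t^{1-b}M(d,t)\to\vol(P)\,\Omega(d)$ as $t\to\infty$.
\end{enumerate}
In particular, $\Omega$ is bounded.
\end{proposition}

\begin{proof}
For nonnegative functions $f$ on $\cT_S$ and $g$ on $\R$, define
\[
A_t(f,g)=\sum_{\fa\ge0}\frac1{\cN\fa}\sum_{n(x)=d+\beta\fa}f(x_S)\,g\big(h_S(x_S)+\log\cN\fa-t\big).
\]
Then $e^{-t}M(d,t)=A_t(f_0,g_0)$, where $g_0(z)=e^z$ for $z\le0$ and $g_0(z)=0$ otherwise.

(a) Let $Q\subseteq N_\R^S$ be a unit cube, $k\ge0$ an integer, and $t\ge0$. We claim that, uniformly in $d$, $Q$ and $k$,
\begin{equation}\label{eq:cell}
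A_t\big(\mathbf 1_{\ell_S^{-1}(Q)},\mathbf 1_{[-k-1,-k]}\big)\ll(1+t)^{b-1}.
\end{equation}
Suppose $(\fa,x)$ contributes, and put $\tau=\lambda(1,\fa)$. Then $\tau\ge0$ and $\tr\tau\le t+c_2$. The slope is Lipschitz, so $h_S$ is constant up to $O(1)$ on $\ell_S^{-1}(Q)$. Thus $\tr\tau$ is determined up to $O(1)$. By \eqref{eq:product} and \eqref{eq:kill}, $\Phi(\tau)=-\deg(x_S,d)$ is also determined up to $O(1)$.

So $\tau$ lies within $O(1)$ of a fixed translate of $W_0$, and in a ball of radius $O(1+t)$. This region is covered by $O((1+t)^{b-1})$ unit cubes. Each has $\mu$-measure $O(1)$ by Lemma \ref{lem:hecke}, and each $\fa$ admits $O(1)$ points $x$ by Lemma \ref{lem:finite}(b). This proves \eqref{eq:cell}.

By \eqref{eq:coercive}, $f_0$ and $g_0$ decay exponentially in $Q$ and $k$. Summing \eqref{eq:cell} gives (a) for $t\ge0$. For $t<0$ it suffices to note that $M(d,t)\le M(d,0)$, and that $M(d,t)=0$ when $t<-c_2$.

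(b) We first show that, for nonnegative $f\in C_c(\cT_S)$ and $g\in C_c(\R)$,
\begin{equation}\label{eq:smooth}
t^{1-b}A_t(f,g)\longrightarrow\vol(P)\,\Omega_f(d)\int_\R g.
\end{equation}
For $j=(u,\fb)$, define
\[
\Psi(j)=\sum_{n(x)=d+\beta\fb}f(x_S-\beta u)\,g\big(h_S(x_S-\beta u)+\tr\lambda(j)\big).
\]
The sum is locally finite by Lemma \ref{lem:finite}. So $\Psi$ is a continuous function on $J$, invariant under $s(W_0)$. On its support $\tr\lambda(j)$ is bounded, and so is
\[
\Phi\lambda(j)=-\deg(x_S-\beta u,d).
\]
Hence its support is compact modulo $s(W_0)$. Since $\beta(s(w))=0$, translation by $s(w)$ changes only the argument of $g$. Therefore
\[
A_t(f,g)=\int_J\Psi(j-s(tw))\,d\mu(j),\qquad
\int_{J/s(W_0)}\Psi\,dj=\Omega_f(d)\int_\R g.
\]

Choose a lattice $\Xi\subseteq W_0$ of covolume $1$ and a linear projection $\pr:\R^I\to W_0$. Choose $\vartheta\in C_c(W_0)$ whose $\Xi$-translates sum to $1$. Then $\Psi_0=\Psi\cdot(\vartheta\circ\pr\circ\lambda)$ lies in $C_c(J)$. We have $\int_J\Psi_0\,dj=\int_{J/s(W_0)}\Psi\,dj$, and
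\[
A_t(f,g)=\sum_{\xi\in\Xi}\int_J\Psi_0\big(j-s(tw+\xi)\big)\,d\mu(j).
\]
Each term is $O(1)$. The measure $\mu$ is supported where $\lambda\ge0$, and $w$ has positive coordinates. So there is a constant $c_3$ such that a term vanishes unless $\xi\in(t+c_3)(P-w)$. On the other hand, if $\xi\in(t-\sqrt t)(P-w)$, then every coordinate of $tw+\xi$ is at least $\sqrt t\min_\alpha w_\alpha$. By Lemma \ref{lem:hecke}, these terms tend uniformly to $\int_J\Psi_0\,dj$. Both dilates of $P-w$ contain $(\vol(P)+o(1))t^{b-1}$ points of $\Xi$. This proves \eqref{eq:smooth}.

By approximating from above and below, \eqref{eq:smooth} also holds for $g=g_0\mathbf 1_{[-k,0]}$. Now let $k\to\infty$, and let $f$ increase to $f_0$ through compactly supported functions that agree with $f_0$ on an exhausting sequence of compact sets. By \eqref{eq:cell}, the resulting error in $t^{1-b}A_t(f_0,g_0)$ tends to $0$ uniformly in $t\ge1$. Also $\Omega_f(d)\to\Omega(d)$ by monotone convergence, and $\int g_0=1$. This gives (b).
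\end{proof}

\subsection{Summing over the remaining valuations}

Consider the convolution algebra of formal sums $\nu=\sum\nu(d,z)[d,z]$, over $(d,z)\in D\times\R_{\ge0}$, for which
\[
\|\nu\|=\sum|\nu(d,z)|e^{-z}<\infty.
\]
It is a Banach algebra. For $v\notin S$, put
\[
\nu_v=\Big(\sum_{n\in\cM^{\Gamma_v}}[n,\varphi(n)\log q_v]\Big)\prod_{\fp\mid v}\big(1-[\beta\fp,\log\cN\fp]\big).
\]
By Lemma \ref{lem:LP}(b) and \eqref{eq:coercive}, the first factor is
\[
1+\sum_{n\in\cI^{\Gamma_v}}[n,\log q_v]+O(q_v^{-1-\eta}).
\]
The primes of norm $q_v$ correspond exactly to the elements of $\cI^{\Gamma_v}$. The linear terms therefore cancel, and $\|\nu_v-1\|\ll q_v^{-1-\eta}$. So $\nu=\prod_{v\notin S}\nu_v$ converges.

Unique factorization of ideals gives
\[
\sum_{\substack{d\in D\\ d_v\in\cM\ \forall v}}\Big[d,\sum_v\varphi(d_v)\log q_v\Big]
=\nu\cdot\sum_{\fa\ge0}[\beta\fa,\log\cN\fa].
\]
This is an identity of formal sums, each with finitely many terms below any bound on the second coordinate. It follows that
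\[
Z(B)=\sum_{(d,z)}\nu(d,z)\,M(d,t-z).
\]
For $t\ge1$, Proposition \ref{prop:model}(a) gives $e^{-t}t^{1-b}M(d,t-z)\ll e^{-z}$. By dominated convergence,
\begin{equation}\label{eq:limit}
e^{-t}t^{1-b}Z(B)\longrightarrow\vol(P)\sum_{(d,z)}\nu(d,z)e^{-z}\,\Omega(d).
\end{equation}

The coefficients of $\nu$ have both signs, but \eqref{eq:invariance} lets us pass to $\bar D$. Let $[d]$ denote the basis element of $\ell^1(\bar D)$ given by the class of $d$. The rule $[d,z]\mapsto e^{-z}[d]$ is a continuous algebra homomorphism. Since $\beta\fp$ is zero in $\bar D$, it sends $\nu_v$ to
\[
\theta_v=\prod_{\fp\mid v}\Big(1-\frac1{\cN\fp}\Big)\sum_{n\in\cM^{\Gamma_v}}q_v^{-\varphi(n)}[n],
\]
which has nonnegative coefficients. The group $\bar D$ is a direct sum over $v$. So the image $\theta$ of $\nu$ has coefficients $\theta(d)=\prod_v\theta_v(d_v)$, where $\theta_v(0)=1+O(q_v^{-1-\eta})$. As $t=a\log B$, the limit \eqref{eq:limit} is the asserted asymptotic, with
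\begin{equation}\label{eq:C}
C=a^{b-1}\vol(P)\sum_{d\in\bar D}\theta(d)\,\Omega(d).
\end{equation}

Suppose the conditions are viable. Choose $x$ with $\omega(x_S)>0$ and $n_v(x)\in\cM$ for all $v\notin S$, and put $d=n(x)$. Every factor of $\theta(d)$ is positive, so $\theta(d)>0$. The term of $\Theta_{f_0,d}$ indexed by $x$ is positive near the identity of $J$, so $\Omega(d)>0$. All terms of \eqref{eq:C} are nonnegative, and hence $C>0$. If the conditions are not viable, then $Z(B)=0$ and $C=0$. This proves Theorem \ref{thm:general}. \qed

\subsection{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:campana}}

In each case we take $\omega=1$. The identity point shows that the conditions are viable.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:general} with $\cM=N$, so that $\cG=\cG_0$. By Proposition \ref{prop:dict}(b) and Lemma \ref{lem:LP}(d), we have $a=a(\cL,c)$ and $b=b(\cL,c)$.
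\end{proof}

\textbf{Remark:} In the Fano conjecture, $\cL$ is anticanonical and $\age+c\ge1$ on twisted sectors, with equality somewhere if $\dim\cX=0$. Then $a=1$ and $m=0$. The set $\cI$ consists of the $\bb_\rho$ and the box elements with $\age+c=1$. So $b$ is $\rho(\cX)$ plus the number of sectors with $\age+c=1$, as predicted.

\begin{proof}[Proof of Corollary \ref{cor:campana}]
For a smooth toric variety, $\Bx=\{0\}$ and $r_\rho(n_v(x))$ is the intersection multiplicity of $x$ with $D_\rho$ at $\tilde v$.

(i) Campana points correspond to the set $\cM$ on which each $r_\rho$ is $0$ or at least $e_\rho$. Darmon points correspond to the set on which $e_\rho\mid r_\rho$ for all $\rho$. In both cases $\cG=\{e_\rho\bb_\rho\}_\rho$. Identify a function $\xi$ on $\cG$ with the divisor $\sum_\rho\xi(e_\rho\bb_\rho)e_\rho^{-1}D_\rho$. Then $\varphi$ becomes $\cL$, and the constant function $1$ becomes $-K_X-\sum(1-1/e_\rho)D_\rho$. The cone becomes the effective cone of $X$. Now apply Lemma \ref{lem:LP}(d).

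(ii) Here $N$ is the permutation module on the embeddings of $L$, modulo the diagonal, so $V=0$. The anticanonical weight is $\varphi=\sum_\rho r_\rho$. The valuation of the norm of a primitive representative of $x$ is $\varphi(n_v(x))$. Thus $\cM=\{0\}\cup\{\varphi\ge e\}$. It follows that $a=1/e$, $\cI=\{\varphi=e\}$ and $b=|I|$. The coordinates $r_\rho$ identify $\cI$ with the multisets in the statement.
\end{proof}

\section{Rigid heights}

Call $(\varphi,\cM)$ \textbf{rigid} if $\cI$ spans $N_\R$. This holds for $-K_{\rm orb}$ with $\cM=N$, throughout the Fano conjecture, and in dimension zero. In the last case, Poisson summation on adelic cohomology is known to produce a finite sum of Euler products \cite{FLN,AO}. We show that \eqref{eq:C} has this form in every rigid case. We keep the normalized $\varphi$ and $h_S$.

By Lemma \ref{lem:finite}, the map $\cT\pts K\to\cT_S\times D$ has discrete image $\Lambda$ and a kernel of finite order $\kappa$. Let $\cC=(\cT_S\times D)/\Lambda$. Let $\cC^1\subseteq\cC$ be the kernel of $\deg$, and let $\cC_0\subseteq\cC$ be the image of $J$.

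\begin{lemma}
The group $\cC^1$ is compact. In the rigid case, $\cC_0$ is open and of finite index in $\cC$.
\end{lemma}

\begin{proof}
Form $J$ with $\cA$ in place of $\cI$, and call it $J_\cA$. The formula $n=\{n\}+\sum\lfloor r_\rho(n)\rfloor\bb_\rho$ shows that $(\Z^\cA)^{\Gamma_v}\to N^{\Gamma_v}$ is surjective. Each $T_0(K_v)$ has image of finite index in $\cT\pts{K_v}$. So $J_\cA$ has image of finite index in $\cC$. By \eqref{eq:kill}, the part of this image of degree zero is the image of the compact group $J^1_\cA$. Hence $\cC^1$ is compact.

In the rigid case, $R$ surjects onto the torus $T$ of Lemma \ref{lem:finite}. So $R_S\to\cT_S$ is open, and $\cC_0$ is open. Also $\Phi$ is surjective, so $\cC_0+\cC^1=\cC$. Thus $\cC/\cC_0$ is compact and discrete.
\end{proof}

Assume rigidity, and let $\cB$ be the finite group of characters of $\cC/\cC_0$. For $\chi\in\cB$, write $\chi_S$ and $\chi_v$ for its restrictions to $\cT_S$ and $N^{\Gamma_v}$. Fix a Haar measure $dy$ on $\cT_S$. With counting measure on $D$ and $\Lambda$, it gives a measure on $\cC$. With the quotient measure on $V=\R^I/W$, it then defines $\vol(\cC^1)$.

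\begin{theorem}\label{thm:constant}
In the rigid case,
\[
C=\frac{a^{b-1}\vol(P)\,\kappa\,\zeta^*}{\vol(\cC^1)}\sum_{\chi\in\cB}\int_{\cT_S}\omega e^{-h_S}\chi_S\,dy\ \prod_{v\notin S}\bigg(\prod_{\fp\mid v}\Big(1-\frac1{\cN\fp}\Big)\sum_{n\in\cM^{\Gamma_v}}\frac{\chi_v(n)}{q_v^{\varphi(n)}}\bigg),
\]
and the Euler products converge absolutely.
\end{theorem}

\begin{proof}
Let $F:\cC\to[0,\infty]$ be the $\Lambda$-periodization of $(y,d')\mapsto f_0(-y)\mathbf 1_{d'=0}$. Then
\[
\Theta_{f_0,d}(j)=\kappa F((0,d)+\beta j).
\]
The map $J/s(W)=J^1\times V\to\cC_0$ pushes $dj$ forward to $\zeta^*|\cB|/\vol(\cC^1)$ times the measure of $\cC$. Unfolding $F$ and using orthogonality of characters, we get
\[
\Omega(d)=\frac{\kappa\zeta^*|\cB|}{\vol(\cC^1)}\int_{(y,d)\in\cC_0}f_0(y)\,dy
=\frac{\kappa\zeta^*}{\vol(\cC^1)}\sum_{\chi\in\cB}\chi(0,d)\int_{\cT_S}f_0\chi_S\,dy.
\]
Substitute this into \eqref{eq:C}. The sum of $\theta(d)\chi(0,d)$ over $\bar D$ is the stated product, whose factors are $1+O(q_v^{-1-\eta})$.
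\end{proof}

\begin{corollary}
Ordered by a height attached to $-K_{\rm orb}$, the points of $\cT\pts K$ equidistribute in their closure in $\cT_S$, for the measure $e^{-h_S}dy$ normalized to have mass $1$ there.
\end{corollary}

\begin{proof}
Here $\cI=\cG_0$, so $\beta(D_R)=D$ and $\bar D=0$. By the proof of Theorem \ref{thm:constant}, $C$ is a fixed positive multiple of the integral of $\omega e^{-h_S}$ over the open subgroup of $\cT_S$ generated by $\cT\pts K$ and $\beta(R_S)$. This subgroup is the closure of $\cT\pts K$, because $R(K)$ is dense in $R_S$.
\end{proof}

\begin{example}
For the gerbe of Example \ref{ex:gerbe}, the set $\cG_0$ consists of $\pm(1,1)$, $(1,-1)$, $\pm(1,0)$ and $\pm(0,1)$. These seven elements form five Galois orbits, and $\dim V=1$. So the number of points of orbifold anticanonical height at most $B$ is asymptotic to $CB(\log B)^3$. For the split form of the same stack it is asymptotic to $C'B(\log B)^5$.
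\end{example}

\end{document}
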